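\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Qua{\mathcal{Q}}
\def\SS{\mathcal{S}}
\def\LL{\mathcal{L}}
\def\Sh{\Sigma_{\mathrm{hyp}}}
\def\dimp{\dim_{\mathrm{par}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title{Rigidity of the singular set in the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the one-phase Stefan problem in the plane, we show that the singular set is a locally finite union of points and analytic curves, each contained in one time slice. In particular, there are locally only finitely many singular times. In $\R^d$, the singular set has parabolic dimension at most $d-2$ outside a locally finite family of analytic hypersurfaces without boundary. These hypersurfaces do not occur when a block of ice without cavities melts.
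\end{abstract}

\maketitle

\section{Introduction}
The \textit{one-phase Stefan problem} models the melting of ice in water. The time integral of the temperature solves the parabolic obstacle problem
\begin{equation}\label{SP}
\begin{cases}
\Delta u-u_t=\chi_{\{u>0\}},\quad u\ge0,\quad u_t\ge 0&\text{in }\Omega\times(0,\infty),\\
u_t>0&\text{in }\{u>0\}.
\end{cases}
\end{equation}
Here $\Omega\subset\R^d$ is a domain, $d\ge2$, and $u$ is locally bounded. The ice occupies $\{u=0\}$, and $\partial\{u>0\}$ is the \textit{free boundary}.

By the work of Caffarelli \cite{C1} and Kinderlehrer-Nirenberg \cite{KN1,KN2}, the free boundary is smooth, and analytic in space, outside a closed set $\Sigma$ of \textit{singular points}. At a singular point $X_0$ the solution looks like a quadratic polynomial $p_{X_0}$. The $k$th \textit{stratum} $\Sigma^k$ consists of the points where $\dim\ker D^2p_{X_0}=k$. A time $t$ is \textit{singular} if $\Sigma$ meets $\Omega\times\{t\}$. The basic questions are how large $\Sigma$ is, and how many singular times there are.

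For the elliptic obstacle problem in the plane with analytic data, Sakai \cite{Sak1,Sak2} showed by complex analysis that the singular set is locally a point or an analytic arc. In higher dimensions, the regularity of manifolds covering the strata was studied by Caffarelli \cite{C2}, Colombo-Spolaor-Velichkov \cite{CSV}, Figalli-Serra \cite{FSe} and Franceschini-Zato\'n \cite{FZ}. Savin-Yu \cite{SY} obtained such results for fully nonlinear operators by linearization and the maximum principle.

For \eqref{SP}, covering results go back to Blanchet \cite{B} and Lindgren-Monneau \cite{LM}. The closest work to ours is that of Figalli-Ros-Oton-Serra \cite{FRS}. Let $\dimp$ denote Hausdorff dimension for the distance $|x-y|+|t-s|^{1/2}$. They proved that $\dimp\Sigma\le d-1$, and that outside a set of dimension $d-2$ the singular set is covered by countably many $C^\infty$ manifolds. They also showed that the singular times have Hausdorff dimension zero if $d=2$, and at most $1/2$ if $d=3$. See \cite{MR} for the dimension bound with general obstacles.

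These results allow a Cantor set of singular times, even in the plane. They also allow $\Sigma$ to be a wild subset of a smooth hypersurface. We rule out the second possibility in all dimensions, and the first in the plane.

\begin{thm}\label{Main}
Let $u$ solve \eqref{SP}. Then $\Sigma$ is the disjoint union of two relatively closed sets $\Sh$ and $\Sigma_*$ with the following properties.
\begin{enumerate}
\item $\Sh$ is a locally finite union of sets $S_i\times\{t_i\}$, where $S_i$ is a real analytic hypersurface without boundary, closed in $\Omega$. Near $S_i\times\{t_i\}$, the ice is a layer between two smooth fronts, which meet along all of $S_i$ at time $t_i$.
\item $\dimp\Sigma_*\le d-2$.
\item If $d=2$, then $\Sigma_*$ is locally finite.
\end{enumerate}
In particular, if $d=2$, the singular points in any compact subset of $\Omega\times(0,\infty)$ occur at finitely many times.
\end{thm}

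Since the hypersurfaces cannot end, they are often excluded by topology.

\begin{thm}\label{Block}
Let $\Omega$ be bounded with connected complement. Let $u\in C(\overline\Omega\times[0,\infty))$ solve \eqref{SP}, with $u(\cdot,0)=0$ and $u>0$ on $\partial\Omega\times(0,\infty)$. Then $\dimp\Sigma\le d-2$. If $d=2$, there are finitely many singular points in $\Omega\times[t_1,t_2]$ whenever $0<t_1<t_2$.
\end{thm}

Both theorems are sharp. With $u=t$ on $\partial\Omega$, a spherical shell of ice disappears along a sphere of dimension $d-1$. A rotationally symmetric solid torus disappears along a set containing a sphere of dimension $d-2$. We do not prove that the singular times are locally finite when $d\ge3$.

Let us describe the proof. Near a point of the top stratum the ice is a thin layer, and $u$ linearizes to a solution of the parabolic thin obstacle problem. In Case 1 this solution depends on the variables along the layer, and we show that nearby singular points concentrate on a smaller subspace.

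In Case 2 the layer melts almost uniformly. It was observed in \cite{FRS} that the solution then splits, in the past, into two one-phase solutions. We continue these two solutions forward in time and \textit{let them cross}. The signed distance between their fronts is analytic in space. It depends on the scale where the splitting is made, because holes in the layer couple the two sides. However, a hole of age $\delta$ has an effect of size $e^{-c/\delta}$ at unit distance. Thus we obtain a family of analytic functions that agree up to exponentially small errors.

If this family vanishes to finite order, the holes open as travelling waves, and these carry no singular points. If it vanishes to infinite order, an iteration that squares the error at each step shows that the whole layer disappears at once. This unique continuation property is the main new point.

In Section 2 we collect known results. Section 3 contains a parabolic version of the improvement of monotonicity and convexity from \cite{SY}. Section 4 deals with Case 1. In Section 5 we construct the two fronts, and in Section 6 we use them in Case 2. The last section contains the iteration and the proofs of the theorems.

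\section{Preliminaries and notations}

We write $X=(x,t)$, $x=(x',x_d)$, $H=\Delta-\partial_t$ and $p=\frac12x_d^2$. Balls in $\R^{d-1}$ are denoted by $B_r'$, and
$$Q_r=B_r'\times(-r,r)\times(-r^2,r^2),\qquad Q_r^-=Q_r\cap\{t\le0\}.$$
The rescalings of $u$ are $u_{X_0,r}(x,t)=r^{-2}u(x_0+rx,t_0+r^2t)$. Homogeneity is always understood in this parabolic sense. The class $\Qua$ consists of the polynomials $\frac12x\cdot Bx$ with $B\ge0$ and $\operatorname{tr}B=1$. We write $a_\pm=\max\{\pm a,0\}$.

A \textit{solution} is a function satisfying the first line of \eqref{SP}. The letter $u$ is reserved for one that also satisfies the second. If $v$ and $\tilde v$ are solutions, then $|v-\tilde v|$ is subcaloric. We often use the Gaussian bound: if $w\le1$ is subcaloric in $Q_2^-$ and $w\le0$ for $t\le-\delta$, then
\begin{equation}\label{Gauss}
w\le Ce^{-c/\delta}\quad\text{in }Q_1^-.
\end{equation}

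\subsection{Known results for the Stefan problem}

\begin{prop}[\cite{C1,CF,KN1,B,LM,FRS}]\label{Known}
Let $u$ solve \eqref{SP}.
\begin{enumerate}
\item $D^2u$ is locally bounded, and $u_t$ is continuous and vanishes on $\{u=0\}$.
\item A free boundary point $X_0$ is singular if and only if $\{u(\cdot,t_0)=0\}$ has density zero at $x_0$. In this case $u_{X_0,r}\to p_{X_0}\in\Qua$ locally uniformly as $r\to0$. The set $\Sigma$ is closed, and $X_0\mapsto p_{X_0}$ is continuous on it.
\item $\dimp(\Sigma^0\cup\dots\cup\Sigma^{d-2})\le d-2$.
\end{enumerate}
\end{prop}

The next proposition is the regularity theory at regular points \cite{C1,KN1,KN2,CPS}.

\begin{prop}\label{OnePhase}
There is $\eps_0>0$ such that if $v$ is a solution with $|v-\frac12(x_d)_+^2|\le\eps\le\eps_0$ in $Q_2$, then in $Q_1$
$$\{v>0\}=\{x_d>g(x',t)\},\qquad v=\tfrac12\varphi_+^2,\qquad\|g\|_{C^k}+\|\varphi-x_d\|_{C^k}\le C_k\eps,$$
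where $\varphi=0$ and $|\nabla\varphi|=1$ on the graph of $g$. Each $g(\cdot,t)$ extends holomorphically to the complex $c$-neighborhood of $B_1'$, with $|g|\le C$. If $\tilde v$ is another such solution, then
\begin{equation}\label{Stability}
\|g-\tilde g\|_{C^k(B_1'\times(-1,0])}\le C_k\|v-\tilde v\|_{L^\infty(Q_2^-)}.
\end{equation}
\end{prop}

The linear form of the estimates follows from the partial Legendre transform $v^*(x',y,t)=\sup_{x_d}(x_dy-v)$, $y\ge0$, used in \cite{KN1}. It vanishes on $\{y=0\}$, satisfies $g=v^*_y(x',0,t)$, and solves
$$v^*_t=1+\Delta_{x'}v^*-(1+|\nabla_{x'}v^*_y|^2)/v^*_{yy}.$$
The difference of two transforms is bounded by $\|v-\tilde v\|_{L^\infty}$ and solves a linear equation with uniformly smooth coefficients, so Schauder estimates apply.

Let $\LL=\Delta-\frac12y\cdot\nabla$ and $d\gamma=e^{-|y|^2/4}dy$. For any $W$ and $\lambda$, the function $V(y,s)=e^{\lambda s/2}W(e^{-s/2}y,-e^{-s})$ satisfies
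\begin{equation}\label{SelfSim}
V_s=\LL V+\tfrac\lambda2V-e^{(\lambda-2)s/2}HW.
\end{equation}
We need the following form of Monneau's formula, see \cite{B,FRS}.

\begin{lem}\label{Monneau}
If $0\in\Sigma$ and $|u-p|\le\eps$ in $Q_1^-$, then $|u-p|\le C\eps\rho^2$ in $Q_\rho^-$ for $\rho\le1$, with $C=C(d)$.
\end{lem}

\begin{proof}
Take $\lambda=2$ and $W=\zeta(x)(u-p)$ in \eqref{SelfSim}, with $\zeta$ a cutoff. Where $\zeta=1$ we have $HW=-\chi_{\{u=0\}}$, and $V=-p$ on $\{u=0\}$. So $V_sHW=0$ and $VHW\ge0$ there. Up to errors from the cutoff, $E(s)=\int(|\nabla V|^2-V^2)d\gamma$ is therefore nonincreasing, and $\frac{d}{ds}\int V^2d\gamma\le-2E$. Also $E(\infty)=0$, since $V$ tends to a harmonic quadratic form. After absorbing $V_s$ by Cauchy-Schwarz, the errors are quadratic in $u-p$ and supported in $\{|y|\ge ce^{s/2}\}$. By Caccioppoli's inequality their integral over $(s,\infty)$ is at most $C\eps^2\exp(-ce^s)$. Hence $\int V^2d\gamma\le C\eps^2$. We conclude because $|u-p|$ is subcaloric.
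\end{proof}

\subsection{The thin obstacle problem}
The linearized problem is
\begin{equation}\label{Thin}
\begin{cases}
Hq\le0,\quad q_t\ge0,&\\
q\ge0\ \text{ on }\{x_d=0\},&\\
Hq=0\ \text{ outside }\{x_d=0,\ q=0\}.&
\end{cases}
\end{equation}
Its solutions are $C^{1}$ in $x$ up to $\{x_d=0\}$ from each side \cite{DGPT}. For two solutions, $|q-\tilde q|$ is subcaloric. The even part $q^e$ of a solution with respect to $x_d$ is a solution, and the odd part is caloric. We say that $q$ \textit{vanishes to second order} at $Y$ if $|q|\le C\rho^2$ in $Q_\rho^-(Y)$ for small $\rho$.

Suppose that $v$ is a solution with $|v-p|\le\eps$ in $Q_2^-$, and let $w=(v-p)/\eps$. For $e\perp e_d$ the functions $|w|$, $w_t$, $|w_e|$ and $(w_{ee})_-$ are subcaloric. Energy estimates, together with $Hw\le0$, give
\begin{equation}\label{Lip}
|\nabla w|+|w_t|\le C,\quad w_{ee}\ge-C\quad\text{in }Q_1^-,
\end{equation}
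as in \cite{SY,FRS}. In particular $|x_d|\le C\eps$ on $\{v=0\}\cap Q_1^-$. As $\eps\to0$, the functions $w$ converge uniformly along subsequences to solutions of \eqref{Thin}. Bounded solutions of \eqref{Thin} also satisfy \eqref{Lip}.

\begin{prop}[{\cite[Sections 5 and 6]{FRS}}]\label{Second}
Let $0\in\Sigma^{d-1}$ with $p_0=p$, and let $h(r)=\|u-p\|_{L^\infty(Q_r^-)}$. There is $\lambda\in(2,3]$ such that
$$cR^\lambda\le h(Rr)/h(r)\le CR^4\quad\text{for }R\ge1,\ Rr\le r_0.$$
Every sequence $r\to0$ has a subsequence along which $(u-p)(rx,r^2t)/h(r)$ converges in $\{t\le0\}$ to a nonzero $\lambda$-homogeneous solution $q$ of \eqref{Thin}.
\end{prop}

Since $|u-p|$ is subcaloric, the polynomial bound extends to positive times. So we may assume that the convergence is locally uniform in $\R^{d+1}$. By uniqueness for the Cauchy problem, $q$ is homogeneous in all of $\R^{d+1}$.

\section{Improvement of monotonicity and convexity}

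The first lemma is the parabolic form of an argument of Caffarelli, in the version of \cite[Section 3]{SY}. Let $c_0=1/(4d+2)$.

\begin{lem}\label{Barrier}
Let $u\le C_0$ in the closure of $D=B_1(x_0)\times(t_0-1,t_0)$. Suppose that $w$ is continuous there, $Hw\le0$ in $\{u>0\}$, and for some $\sigma>0$,
$$w\ge0\text{ on }\{u=0\},\qquad w\ge\sigma\text{ on }\{u\ge c_0\},\qquad w\ge-c_0\sigma/C_0\text{ in }D.$$
Then $w(X_0)\ge\sigma u(X_0)/C_0$.
\end{lem}

\begin{proof}
The function $\frac{\sigma}{C_0}\big(u-2c_0(|x-x_0|^2+t_0-t)\big)$ is caloric in $\{u>0\}$. It lies below $w$ on $\{u=0\}$ and on the parabolic boundary of $D$.
\end{proof}

\begin{lem}\label{Convex}
Let $0\in\Sigma$. In a neighborhood of $0$ we have $u_t\ge cu$. If $p_0=p$, then $u$ is convex in $x_d$ near $0$. If $0\in\Sigma^0$, then $u$ is convex in $x$ near $0$, and $0$ is isolated in $\Sigma$.
\end{lem}

\begin{proof}
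For the first claim apply Lemma \ref{Barrier} to $w=u_t$, after a rescaling. For convexity, let $w$ be a second difference quotient of $u_{0,r}$ in a direction $e$ with $D_{ee}p_0\ge c$. It is supercaloric where $u_{0,r}>0$ and nonnegative where $u_{0,r}=0$. Thus $w_-$ is subcaloric. Since $D^2u_{0,r}\to D^2p_0$ in $L^2_{loc}$, we get $w\ge-o(1)$ as $r\to0$. Also $w\ge c/2$ on $\{u_{0,r}\ge c_0\}$. Lemma \ref{Barrier} gives $w\ge0$.

If $0\in\Sigma^0$, the sets $K_t=\{u(\cdot,t)=0\}$ are convex near $0$, and $K_0=\{0\}$. If $|K_{t_1}|=0$, then $u_t$ is caloric, hence positive, for $t>t_1$, and $K_t$ is empty for these times. So $K_t$ is empty for $t>0$ and has nonempty interior for $t<0$. In the latter case it has positive density at each of its points.
\end{proof}

From now on, when we study a point of $\Sigma^{d-1}$, we take it to be the origin and assume $p_0=p$. We fix a box $Q_{r_0}$ where Lemma \ref{Convex} holds, and define the \textit{melting time}
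$$T(x')=\sup\{t\in(-r_0^2,r_0^2):\ u(x',x_d,t)=0\text{ for some }|x_d|<r_0\},$$
with $T=-r_0^2$ if there is no such $t$. By convexity, if a rescaling of $u$ is close to $p$ in a smaller box, then all zeros on the vertical segments through that box lie inside it. So $T$ can be computed from the rescaling.

The next lemma gives closeness to $p$ at small scales around points that need not be singular.

\begin{lem}\label{Flatness}
Given $\eps>0$ there is $\eta>0$ with the following property. Suppose that $|x_1'|+s\le\eta$, and that $|T|\le m\le\eta s^2$ in $B'_{8s}(x_1')$. Let $x_1=(x_1',x_{1,d})$ be a zero of $u(\cdot,-m)$. Then $|u_{(x_1,0),s}-p|\le\eps$ in $Q_8$.
\end{lem}

\begin{proof}
Take a sequence of such rescalings with $\eta\to0$. By Proposition \ref{Known}(1), a subsequence converges to a global solution $v(x)$ of the elliptic obstacle problem with $v(0)=0$. It is convex \cite{C2}. Since $u>0$ over $B'_{8s}(x_1')$ for $t>m$, we have $\Delta v=1$ in $B_1$. So the convex set $\{v=0\}$ has measure zero, and $v=\frac12x\cdot Bx\in\Qua$.

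We use Caffarelli's parabolic monotonicity formula in the localized form of \cite{EP}. If $w_\pm$ are continuous and subcaloric in $Q_1^-$ and $w(0)=0$, then for small $\rho$
$$\rho^{-4}\prod_{\pm}\int_{Q_\rho^-}|\nabla w_\pm|^2\,|t|^{-d/2}e^{|x|^2/4t}\le C\|w\|^4_{L^2(Q_1^-)}.$$
Apply this to $w=D_eu_{(x_1,-m),R}$ with $e\perp e_d$, $R$ fixed and $\rho=s/R$. In the limit we get $|Be|^4\le C\|D_eu_{0,R}\|_{L^2(Q_1^-)}^4$. Letting $R\to0$ gives $Be=0$. Hence $v=p$.
\end{proof}

\section{The top stratum: Case 1}

Given $r_j\to0$, the \textit{limit set} consists of the accumulation points of sequences $Y_j\in\overline Q_1$, where $Y_j$ is a singular point of $u_{0,r_j}$.

\begin{defi}
The point $0\in\Sigma^{d-1}$ is \textit{sparse} if every sequence $r_j\to0$ has a subsequence whose limit set lies in a proper algebraic cone of the space $\{x_d=t=0\}$.
\end{defi}

We first show that solutions of \eqref{Thin} that move rigidly in time have no points of second order.

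\begin{lem}\label{Moving}
Let $q$ be an even solution of \eqref{Thin} in $Q_{\rho_0}^-(Y)$, with $Y\in\{x_d=0\}$. Suppose that for some continuous $b$ and $b_0$,
$$0<q_t=b\cdot\nabla q+b_0q\quad\text{in }\{x_d\neq0\}.$$
Then $q$ does not vanish to second order at $Y$.
\end{lem}

\begin{proof}
By Hopf's lemma, $q_t\ge c|x_d|$ near $Y$. If $q$ vanishes to second order, then $q^\rho=\rho^{-2}q(Y+(\rho x,\rho^2t))$ converges along a subsequence to a solution $q^0$, and
$$c\rho|x_d|\le\partial_tq^\rho=\rho\,b\cdot\nabla q^\rho+\rho^2b_0q^\rho.$$
So $q^0$ is independent of $t$, $|q^0|\le C|x|^2$ in $\R^d$, and $b(Y)\cdot\nabla q^0\ge c|x_d|$. By Almgren's formula $q^0$ is $2$-homogeneous, so it is a polynomial \cite[Lemma 1.3.4]{GP}. But a linear function cannot be bounded below by $c|x_d|$.
\end{proof}

For a quadratic form $A\ge0$ on $\R^{d-1}$, let
$$\Psi_A=|x_d|\Big(t-A(x')+\frac{1+\Delta A}{6}x_d^2\Big).$$
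The next lemma is essentially contained in \cite{FRS}.

\begin{lem}\label{Cubic}
Suppose $\lambda=3$. There are $a>0$ and $A\ge0$ such that every limit $q$ of $r^{-3}(u-p)(rx,r^2t)$ satisfies $q^e=a\Psi_A$ for $t\le0$, and $q-q^e$ is a polynomial. Moreover, for small $r$,
\begin{equation}\label{Hopf}
|u-p|\le Cr^3\text{ in }Q_{8r},\qquad u_t\ge cr\text{ in }Q_{8r}\cap\{|x_d|\ge r\}.
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from Proposition \ref{Second}. Let $\rho=(|x|^2+|t|)^{1/2}$. By \eqref{Lip}, $|x_d|\le C\rho^2$ on $\{u=0\}$. For $M$ large, $x_d+Mx_d^{3/2}-\rho^{3/2}$ is subcaloric in $\{x_d>0,\ t<0\}$. Near $0$, it is positive only where $u>0$. Comparing it with $u_t$, and arguing in the same way for $x_d<0$, gives $u_t\ge c|x_d|-C\rho^{3/2}$ for $t\le0$. Harnack's inequality completes \eqref{Hopf}. It follows that $q_t\ge c|x_d|$ for $t<0$.

For $t<0$, the measure $H\Psi_A$ is a negative density on $\{x_d=0\}$. Take $\lambda=3$ and $W=\zeta(u-p)$ in \eqref{SelfSim}. With $\Psi_A$ and $H\Psi_A$ evaluated at $t=-1$,
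$$\frac{d}{ds}\int V\Psi_A\,d\gamma=\int V\,H\Psi_A\,d\gamma-e^{s/2}\int\Psi_A\,HW\,d\gamma.$$
The first term on the right is nonpositive, since $W\ge0$ on $\{x_d=0\}$. The second is $O(e^{-s/2})$, since the contact set lies in $\{|y_d|\le Ce^{-s/2}(1+|y|)^2\}$. Hence the bounded quantity $\int V\Psi_A\,d\gamma$ has a limit as $s\to\infty$.

The same identity for the homogeneous function $q$ shows that $q=0$ on $\{x_d=0,\ t<0\}$. By reflection and Liouville's theorem, $q$ is a cubic polynomial on each side. From $q_t\ge c|x_d|$ and $Hq\le0$ we get $q^e=a\Psi_A$ with $a>0$ and $A\ge0$. Finally, $q^e$ is determined by its scalar products with all the functions $\Psi_{\tilde A}$, and these do not depend on the subsequence.
\end{proof}

We say that $0\in\Sigma^{d-1}$ is \textit{flat} if $\lambda=3$ and $A=0$. The \textit{main result} of this section is the following.

\begin{prop}[Case 1]\label{Case1}
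Let $0\in\Sigma^{d-1}$. Every limit set lies in $\{x_d=t=0\}$. If $0$ is not flat, then it is sparse.
\end{prop}

\begin{proof}
Pass to a subsequence along which Proposition \ref{Second} gives a limit $q$. We claim that $q^e_t>0$ in $\{x_d\ne0\}$. By homogeneity and the strong maximum principle, it suffices to see that $q^e$ depends on $t$ in $\{t<0\}$. For $\lambda=3$ this is Lemma \ref{Cubic}. For $\lambda<3$, the odd part of $q$ is caloric with non-integer homogeneity, so it vanishes. The claim then follows because the elliptic thin obstacle problem has no homogeneous solutions of degree in $(2,3)$, see \cite{FSa}.

Let $Y_j\to Y$ be singular points of $u_{0,r_j}$, and let $\eps_j=h(r_j)/r_j^2$. By \eqref{Lip}, their $x_d$-coordinates are $O(\eps_j)$. Apply Lemma \ref{Monneau} at $Y_j$ and divide by $\eps_j$. In the limit, $q+cx_d$ vanishes to second order at $Y$ for some constant $c$. Hence so does $q^e$. Since $2tq^e_t=\lambda q^e-x\cdot\nabla q^e$, Lemma \ref{Moving} shows that $Y=(y',0,0)$. This proves the first statement.

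If $\lambda=3$, vanishing to second order forces $A(y')=0$. This defines a proper subspace unless $0$ is flat.

Suppose now that $\lambda<3$, so that $q=q^e$. Let $K=\{x:x_d=0,\ q(x,-1)=0\}$. Since $\lambda$ is not an integer, $K$ is neither empty nor the whole hyperplane. In particular $K^c$ is connected.

\textit{Step 1: $q_{ee}\ge0$ for $t<0$ and $e\perp e_d$.}

Let $\mu=(\lambda-2)/2$. At $t=-1$, the function $\theta=q_t$ is positive in $K^c$ and solves $\LL\theta+\mu\theta=0$ there. The negative parts of the second difference quotients of $q$ in the direction $e$ are subcaloric and vanish on the contact set. By \eqref{Lip} they have uniform polynomial bounds. Hence $v=(q_{ee})_-(\cdot,-1)$ lies in $H^1_0(K^c,d\gamma)$ and satisfies $\LL v+\mu v\ge0$. By Picone's identity and approximation,
$$\int_{K^c}\theta^2|\nabla(v/\theta)|^2d\gamma\le\int(|\nabla v|^2-\mu v^2)\,d\gamma\le0.$$
So $v=c\theta$. If $c>0$, restrict $q(\cdot,-1)$ to a line in $\{x_d=0\}$ of direction $e$ that is not contained in $K$. We obtain a nonzero, nonnegative $C^1$ function on $\R$ that is strictly concave where it is positive. This is impossible, so $v=0$.

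\textit{Step 2: $y'\cdot\nabla_{x'}q=0$ for $t<0$.}

By homogeneity and the vanishing at $Y$, for fixed $(x,t)$ with $t<0$ we have $q(x'+Ry',x_d,t)=O(R^{\lambda-2})=o(R)$ as $R\to\infty$. This function of $R$ is convex, so it is nonincreasing. Thus $\psi=-y'\cdot\nabla_{x'}q$ is nonnegative, $(\lambda-1)$-homogeneous, and caloric in $\{x_d>0\}$. Green's formula at $t=-1$ gives
$$\frac{\lambda-2}{2}\int_{\{x_d>0\}}\psi\,x_d\,d\gamma=-\int_{\{x_d=0\}}\psi\,e^{-|x'|^2/4}dx'\le0.$$
So $\psi=0$.

Therefore $y'$ lies in the subspace of directions along which $q$ is invariant. This subspace is proper, since $K$ is neither empty nor the hyperplane.
\end{proof}

\section{Separation into two fronts}

\begin{defi}
We write $u\in\SS(\eps,\omega,\delta)$ if $u$ solves \eqref{SP} in $Q_8$, is convex in $x_d$, and
$$|u-p|\le\eps\text{ in }Q_8,\qquad u_t\ge\omega\text{ in }Q_8\cap\{|x_d|\ge1\},\qquad|T|\le\delta\text{ in }B_8'.$$
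\end{defi}

In this section $\eps$ and $\delta$ are smaller than a dimensional constant, and $\omega>0$. We allow $\delta=0$, with $e^{-c/0}=0$.

For $t\le-\delta$, every vertical segment contains a zero of $u$. By convexity, $\{u>0\}$ is then the disjoint union of the open sets $\{\pm D_du>0\}$. So
$$u^\pm=u\chi_{\{\pm D_du>0\}}$$
are solutions for $t\le-\delta$. We extend them to $Q_7$ by solving the obstacle problem for $t>-\delta$, with the data $u^\pm(x,-\delta)$ on the whole parabolic boundary. By comparison with time translates, $u^\pm$ remain nondecreasing in $t$. Let $U=u^++u^-$.

\begin{lem}\label{Fronts}
Let $u\in\SS(\eps,\omega,\delta)$. Then $U\le u$, and the following hold.
\begin{enumerate}
\item In $Q_4$ we have $u^\pm=\frac12(\varphi^\pm)_\pm^2$ and $\{u^\pm>0\}=\{\pm(x_d-g^\pm)>0\}$, where $\varphi^\pm$ and $g^\pm$ satisfy the estimates of Proposition \ref{OnePhase}.
\item The gap $G=g^+-g^-$ satisfies $-C\eps\le G_t\le-c\omega$.
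\item $\displaystyle\sup_{B_1'}|T|\le\frac C\omega\Big(\sup_{B_4'}|G(\cdot,0)|+\eps e^{-c/\delta}\Big)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $HU\ge1$ in $\{U>0\}$, comparison gives $U\le u$. Hence, for $t\ge-\delta$,
\begin{equation}\label{Increment}
0\le u^\pm(x,t)-u^\pm(x,-\delta)\le u(x,t)-u(x,-\delta)\le2\eps.
\end{equation}
For $t\le-\delta$ we have $|u^\pm-\frac12(x_d)_\pm^2|\le2\eps$, because $p\le\eps$ on $\{u=0\}$. Thus Proposition \ref{OnePhase} gives (1). The functions $u^\pm_t\ge0$ are caloric in $\{u^\pm>0\}$, and equal $u_t$ there for $t\le-\delta$. By Harnack's inequality and Hopf's lemma, $u^\pm_t\ge c\omega(\varphi^\pm)_\pm$ in $Q_4$. This gives (2).

For (3), let $t_1=\frac C\omega\sup_{B_4'}|G(\cdot,0)|$. We may assume that $t_1\le\delta$. By (2), $G<0$ for $t>t_1$. Then $u\ge U>0$, so $T\le t_1$.

For $t\le-t_1$ we have $G\ge0$, so $U$ is a solution in $Q_4\cap\{t\le-t_1\}$. By \eqref{Gauss}, $u-U\le z:=C\eps e^{-c/\delta}$ in $Q_3\cap\{t\le-t_1\}$. Let $t_2=Mz/\omega$ with $M$ large. We may assume that $t_2\le\delta$. For $t\le-t_1-t_2$, consider
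$$w(x,t)=U(x,t+t_2)-u(x,t).$$
It is supercaloric in $\{u>0\}$ and nonnegative on $\{u=0\}$. Also $w\ge-z$ everywhere, and $w\ge(cM-1)z$ on $\{u\ge c_0\}$. Lemma \ref{Barrier} gives $u(\cdot,-t_1-t_2)\le U(\cdot,-t_1)$ in $B_1'\times(-1,1)$. The right side vanishes on the graph of $g^+$. So $T\ge-t_1-t_2$ in $B_1'$.
\end{proof}

If $u_{(x_1,0),s}\in\SS(\eps,\omega,\delta)$ has gap $G$, we call
$$f(x')=s\,G\big((x'-x_1')/s,0\big),\qquad x'\in B'_{4s}(x_1'),$$
the \textit{gap function} at $x_1$ and scale $s$. It is holomorphic and bounded in the complex $cs$-neighborhood of this ball.

\begin{lem}\label{Consistent}
Let $f$ and $\tilde f$ be gap functions at scales $s/8\le\tilde s\le s$, with possibly different centers. Suppose that both rescalings satisfy the bounds with the same $\eps$ and $\delta$. Then on the intersection of the two balls,
$$|D^k(f-\tilde f)|\le C_k\,\eps s^{1-k}e^{-c/\delta}.$$
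\end{lem}

\begin{proof}
In the original variables, $u^+$ and $\tilde u^+$ coincide for $t\le-\delta s^2$. By \eqref{Increment} they differ by at most $C\eps s^2$. Consider a box of size comparable to $s$, centered on the upper front over a point of the intersection. There both functions are $C\sqrt\eps s^2$-close to the same half-space solution. Apply \eqref{Gauss} to $|u^+-\tilde u^+|$, and then \eqref{Stability}. The lower fronts are treated in the same way.
\end{proof}

\section{The top stratum: Case 2}

In this section $0$ is a flat point, and constants may depend on $u$.

\begin{lem}\label{Start}
For small $r$ we have $u_{0,r}\in\SS(Cr,cr,\delta(r))$, where
$$\delta(r)=r^{-2}\sup_{B'_{8r}}|T|\to0.$$
The gaps $G_r$ satisfy $G_r/r\to-2at$ in $C^k(B_4'\times[-1,0])$ for every $k$.
\end{lem}

\begin{proof}
The bounds on $\eps$ and $\omega$ are \eqref{Hopf}. Let $q$ be a limit of $(u_{0,r}-p)/r$. Then $q^e(\cdot,0)=a|x_d|^3/6$, and $q^e$ is supercaloric. So $q>0$ on $\{x_d=0,\ t>0\}$, which gives $T\le o(r^2)$ in $B'_{8r}$.

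For the lower bound we use a barrier as in \cite[Lemma 4.1]{SY}. Fix $\eta>0$ and $|y'|\le8$, and let $Y=(y',0,-\eta)$. For some constant $b$ we have $q\le bx_d-\frac12a\eta|x_d|$ in a small box $Q_\rho^-(Y)$. Let $y_r'\to y'$. The function
$$\Phi=\tfrac12(1-2dr)(x_d+rb)^2+r\big(|x'-y_r'|^2-\eta-t\big)$$
is nonnegative for $t\le-\eta$, and $H\Phi\le1$. Also
$$(\Phi-p)/r\to bx_d-dx_d^2+|x'-y'|^2-\eta-t.$$
For $\rho$ small, this limit exceeds $q$ on the parabolic boundary of $Q_\rho^-(Y)$. So $u_{0,r}\le\Phi$ for small $r$, and $u_{0,r}(y_r',-rb,-\eta)=0$. By compactness, $T\ge-o(r^2)$ in $B'_{8r}$.

Finally, $(\varphi^\pm-x_d)/r$ converge smoothly along subsequences to functions $\pi^\pm$. For $t<0$ we have $q=x_d\pi^\pm$ in $\{\pm x_d>0\}$. Hence $G_r/r\to(\pi^--\pi^+)|_{x_d=0}=-2at$.
\end{proof}

Let $r_i=8^{-i}$, $\delta_i=\delta(r_i)$ and $F_i=G_{r_i}(\cdot,0)/r_i$. Then $F_i\to0$ in $C^k(B_4')$. With $\eta_i=e^{-c/\delta_i}$, Lemmas \ref{Consistent} and \ref{Fronts}(3) give
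\begin{equation}\label{Recursion}
\|F_{i+1}-64F_i(\cdot/8)\|_{C^k(B_4')}\le C_k\eta_i^2,\qquad\delta_{i+1}\le C\big(\|F_i\|_{L^\infty(B_4')}+\eta_i\big).
\end{equation}

\begin{lem}\label{Dichotomy}
One of two alternatives holds.
\begin{enumerate}
\item There are positive numbers $M_i\to0$ with $\delta_i\le CM_i$, such that every subsequence of $F_i/M_i$ has a further subsequence converging in $C^1(B_4')$ to a nonzero homogeneous polynomial of degree at least $2$.
\item $\delta_i+\|F_i\|_{C^k(B_4')}=O(r_i^N)$ for all $k$ and $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $k\ge3$, and define
$$b_i^j=|D^jF_i(0)|\ \ (j<k),\qquad b_i^k=\|D^kF_i\|_{L^\infty(B_4')}+\eta_i,\qquad M_i=\sum_{j\le k}b_i^j.$$
Then $\|F_i\|_{C^k}+\delta_{i+1}\le CM_i$. Since $\eta_{i+1}=o(\delta_{i+1})$, \eqref{Recursion} gives
$$b_{i+1}^j=8^{2-j}b_i^j+o(M_i)\ \ (j<k),\qquad b_{i+1}^k\le8^{2-k}b_i^k+o(M_i).$$
If $M_i=0$ for some large $i$, it stays zero and (2) holds. Otherwise, for $N<k$, let $X_i=\sum_{j\le N}b_i^j$ and $Y_i=M_i-X_i$. Then
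$$X_{i+1}\ge8^{2-N}X_i-o(M_i),\qquad Y_{i+1}\le8^{1-N}Y_i+o(M_i).$$
So $Y_{i+1}/X_{i+1}\le Y_i/(4X_i)+o(1)$ as long as $Y_i/X_i$ is bounded. Consequently either $Y_i=o(X_i)$ or $X_i=o(Y_i)$.

Suppose that $Y_i=o(X_i)$ for some $N<k$, and take the least such $N$. Then $b_i^N/M_i\to1$, so the limits of $F_i/M_i$ are nonzero homogeneous polynomials of degree $N$. Also $M_{i+1}/M_i\to8^{2-N}$. Hence $\delta_i\le CM_i$, and $M_i\to0$ forces $N\ge2$. This is (1).

If there is no such $N$, then $b_i^k/M_i\to1$ and $M_i=O(r_i^{k-3})$. If this happens for every $k$, we have (2).
\end{proof}

\begin{prop}[Case 2, finite order]\label{Case2}
In alternative (1), the point $0$ is sparse.
\end{prop}

\begin{proof}
It suffices to consider subsequences of $r_i$ along which $F_i/M_i\to P$. By Proposition \ref{Case1}, the limit set consists of points $(y',0,0)$. We show that $\nabla P(y')=0$.

Suppose not. We drop the index, write $r=r_i$, and rename $u_{0,r}$ as $u$. Let $X_*=(x_*,t_*)\to(y',0,0)$ be singular points of $u$.

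Define the collision time $\tau$ in $B_4'$ by $G(x',\tau(x'))=0$. By Lemma \ref{Start}, $|\tau|\le CM_i$ and $\nabla\tau/M_i\to\nabla P/(2a)$ uniformly. So $\sigma=|\nabla\tau(x_*')|$ is comparable to $M_i$, and
$$\delta+|\tau|+|\nabla\tau|\le C\sigma,\qquad\sigma\to0.$$
Since $U(X_*)=0$, we have $t_*\le\tau(x_*')$. Let
$$\ell^2=\sigma^2+\tau(x_*')-t_*.$$
Then $\ell\to0$. Along a subsequence, $\nabla\tau(x_*')/\ell\to\xi$ and $(\tau(x_*')-t_*)/\ell^2\to b\ge0$, with $|\xi|^2+b=1$. We blow up at $X_*$ at scale $\ell$, and only consider times $t\le t_*$.

\textit{Step 1: The limit of $U$.}

Let $\nu$ be the upward unit normal to $g^+(\cdot,t_*)$ over $x_*'$, and let $n(x)=(x-x_*)\cdot\nu$. At $(x_*',t_*)$ we have $0\le G\le Cr\ell^2$ and $|\nabla G|\le Cr\ell$, and $x_*$ lies between the two fronts. Therefore
$$|\varphi^\pm(X_*)|\le Cr\ell^2,\qquad|\nabla\varphi^\pm(X_*)-\nu|\le Cr\ell.$$
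By Taylor's theorem, $(\varphi^\pm-n)(X_*+(\ell x,\ell^2t))/(r\ell^2)$ converge along a subsequence to polynomials $\pi^\pm$. Since $\nu\to e_d$, the functions
$$(r\ell^3)^{-1}\big(U-\tfrac12n^2\big)(X_*+(\ell x,\ell^2t))$$
converge to a function $q_0$, which equals $x_d\pi^\pm$ and is caloric in $\{\pm x_d>0\}$. We have $-G=(2a+o(1))\,r\,(t-\tau(x'))$ near $X_*$. So $\pi^+-\pi^-=2a(t-b-\xi\cdot x')$ on $\{x_d=0\}$. These Cauchy data determine the even part:
$$q_0^e=a|x_d|\big(t-b-\xi\cdot x'+x_d^2/6\big).$$

\textit{Step 2: For some $\kappa\in(0,1)$, in $Q_3\cap\{t\le t_*\}$,}
\begin{equation}\label{Error}
0\le u-U\le Cr\sigma^3e^{\kappa(t-\tau(x'))/\sigma^2}+Cre^{-c/\sigma}.
\end{equation}

We have $H(u-U)\ge-\chi_O$, where $O=\{u^+>0\}\cap\{u^->0\}\cap Q_4$. Let $z$ be the heat potential of $\chi_O$. Then $u-U-z$ is subcaloric in $Q_4$, at most $Cr$, and nonpositive for $t\le-\delta$. Since $t_*+\delta\le C\sigma$, the Gaussian bound gives $u-U\le z+Cre^{-c/\sigma}$.

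The vertical section of $O$ over $(x',t)$ has length at most $Cr(t-\tau(x'))_+$. If $\Gamma$ is the heat kernel in $\R^{d-1}$, it follows that
$$z(x,t)\le Cr\int_0^\infty\!\!\int s^{-1/2}\,\Gamma(v,s)\big(t-s-\tau(x')+C\sigma|v|\big)_+\,dv\,ds.$$
Now use $\alpha_+\le\kappa^{-1}\sigma^2e^{\kappa\alpha/\sigma^2}$ and
$$\int\Gamma(v,s)e^{C\kappa|v|/\sigma}dv\le Ce^{C_1\kappa^2s/\sigma^2}.$$
For $\kappa<1$ with $C_1\kappa\le1/2$, we obtain \eqref{Error}.

\textit{Step 3: The limit of $u$.}

By Steps 1 and 2 and \eqref{Lip}, the same rescalings of $u-\frac12n^2$ converge to a solution $q$ of \eqref{Thin} in $\{t\le0\}$. By Lemma \ref{Monneau}, $q^e$ vanishes to second order at $0$.

If $\xi=0$, then $b=1$ and \eqref{Error} gives $q=q_0$. But $q_0^e$ vanishes only to first order at $0$. So $\xi\ne0$, and
\begin{equation}\label{Wave}
0\le q^e-q_0^e\le Ce^{\kappa(t-\xi\cdot x')/|\xi|^2}.
\end{equation}
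The translations $(x',t)\mapsto(x'-s\xi/|\xi|^2,t-s)$, $s>0$, preserve $q_0^e$ and the right side of \eqref{Wave}. Let $w$ be the difference between $q^e$ and such a translate. Then $|w|$ is subcaloric and satisfies the bound in \eqref{Wave}. Comparing with the caloric extension of this bound from time $t_0<t$,
$$|w(x,t)|\le C\exp\Big(\frac{\kappa(t_0-\xi\cdot x')+\kappa^2(t-t_0)}{|\xi|^2}\Big).$$
Since $\kappa<1$, letting $t_0\to-\infty$ gives $w=0$. Hence $q^e_t=-|\xi|^{-2}\xi\cdot\nabla_{x'}q^e$. By \eqref{Wave} and the strong maximum principle, $q^e_t>0$ in $\{x_d\ne0\}$. This contradicts Lemma \ref{Moving}.
\end{proof}

\section{Iteration scheme and proof of main results}

We now treat alternative (2). We use the following consequence of the two-constants theorem. Let $f$ be holomorphic with $|f|\le C$ in the complex $cs$-neighborhood of $B'_{4s}$. If $|f|\le\eta\le1$ on a real ball of radius $s/8$ contained in $B'_{4s}$, or on one of radius $c's$, then
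\begin{equation}\label{TwoConstants}
|f|\le C\eta^\theta\quad\text{in the complex }\tfrac12cs\text{-neighborhood of }B'_{4s},
\end{equation}
where $\theta\in(0,1)$ does not depend on $s$.

\begin{lem}\label{Squaring}
Let $0$ be a flat point in alternative (2). There are $\beta,R_0>0$ such that if $R\le R_0$, $0<m^\beta\le R/200$, and $|T|\le m$ in $B'_R$, then
$$|T|\le m^2\quad\text{in }B'_{R-100m^\beta}.$$
\end{lem}

\begin{proof}
\textit{Step 1: The gap is exponentially small near $0$.}

Let $f_i=r_i^2F_i(\cdot/r_i)$ be the gap function at $0$ and scale $r_i$. Let $i_0$ be the first index with $r_{i_0}\le R/100$. For $i\ge i_0$ we have $\sup_{B'_{8r_i}}|T|\le\min\{m,r_i^{12}\}$ if $R_0$ is small. So $\delta_i\le m^{1/2}r_i^4$. By Lemma \ref{Consistent} and \eqref{TwoConstants},
$$|f_i-f_{i+1}|\le C\exp(-cm^{-1/2}r_i^{-4})\quad\text{in }\{|z|\le cr_i\}.$$
In alternative (2), every derivative of $f_i$ at $0$ tends to $0$ as $i\to\infty$. Hence, by Cauchy's estimates, for $n\le m^{-1/2}$ the Taylor term of $f_{i_0}$ of degree $n$ is bounded on $\{|z|=1\}$ by
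$$C\sum_{i\ge i_0}(cr_i)^{-n}\exp(-cm^{-1/2}r_i^{-4})\le\exp(-m^{-1/2}).$$
For $n>m^{-1/2}$ we use Cauchy's estimates for $f_{i_0}$ itself. Summing the Taylor series in a smaller ball, and using \eqref{TwoConstants} again, we get
\begin{equation}\label{Center}
|f_{i_0}|\le C\exp(-cm^{-1/2})\quad\text{in }B'_{4r_{i_0}}.
\end{equation}

\textit{Step 2: Propagation towards $\partial B'_R$.}

For $x'\in B'_{R-100m^\beta}$, let $s(x')=(R-|x'|)/100\ge m^\beta$. Take $\beta\le1/4$, so that $m/s^2\le m^{1/2}$. By Lemmas \ref{Flatness} and \ref{Convex}, the rescaling at scale $s=s(x')$ about a suitable point over $x'$ belongs to $\SS(\eps,cs^2,m^{1/2})$, with $\eps$ a small dimensional constant. Let $f_{x'}$ be its gap function.

Join $0$ to $x'$ along the radius, with steps of length at most the local value of $s$. This takes at most $C|\log s(x')|$ steps. By Lemma \ref{Consistent}, consecutive gap functions differ by at most $C\exp(-cm^{-1/2})$. The same holds for $f_{i_0}$ and the first of them. Starting from \eqref{Center} and using \eqref{TwoConstants} at each step, we find
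$$\sup_{B'_{4s}(x')}|f_{x'}|\le C\exp(-cs^{C_2}m^{-1/2})\le C\exp(-cm^{-1/4}),$$
provided that $C_2\beta\le1/4$. Here $C_2$ does not depend on $\beta$. Lemma \ref{Fronts}(3), scaled back, gives
$$|T(x')|\le Cs^{-1}\exp(-cm^{-1/4})\le m^2$$
if $R_0$, and hence $m$, is small.
\end{proof}

\begin{prop}[Case 2, infinite order]\label{UC}
In alternative (2), near $0$ the singular set coincides with $S\times\{0\}$ for a real analytic hypersurface $S$. For $t<0$ the ice is a layer between two disjoint smooth fronts, which meet along $S$ at $t=0$. For $t>0$ we have $u>0$.
\end{prop}

\begin{proof}
Since $T$ vanishes to infinite order at $0$, we can choose $R$ small and $m>0$ with $|T|\le m$ in $B'_R$ and $m^\beta\le R/1000$. For $R$ small we have $100\sum_{j\ge0}m^{2^j\beta}\le R/2$. So Lemma \ref{Squaring} can be applied indefinitely, with $m^{2^j}$ in place of $m$. It gives $T=0$ in $B'_{R/2}$.

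Thus $\delta_i=0$ for large $i$. By Lemma \ref{Consistent}, the analytic functions $f_i$ then agree near $0$. All their derivatives vanish at $0$, so $f_i=0$. For $t\le0$ we have $u=u^++u^-$, with $G>0$ for $t<0$ and $G=0$ at $t=0$. So all free boundary points with $t<0$ are regular. The set $\{u(\cdot,0)=0\}$ is the analytic graph $S$ of $g^+(\cdot,0)$. It has measure zero, so all its points are singular. Since $T=0$, we have $u>0$ for $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\Sh$ be the set of singular points near which the conclusion of Proposition \ref{UC} holds, and let $\Sigma_*=\Sigma\setminus\Sh$. Then $\Sh$ is open in $\Sigma$ and contained in $\Sigma^{d-1}$. Its tangent plane at $X$ is $\ker D^2p_X$. By Propositions \ref{Case1}, \ref{Case2} and \ref{UC},
\begin{equation}\label{Alt}
\text{every point of }\Sigma^{d-1}\text{ either is sparse or belongs to }\Sh.
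\end{equation}

We show that $\Sh$ is closed. Let $X_j\in\Sh$ converge to $0$. By the continuity of $p_X$, the set $\Sigma^{d-1}$ is closed, and we may assume $p_0=p$. In a fixed neighborhood of $0$, the tangent planes of $\Sh$ have slope less than $1/2$. Fix $\rho_0$ small. Let $\rho_j\le\rho_0$ be the largest radius such that $\Sh\cap\{t=t_j\}$ contains an analytic graph over $B'_{\rho_j}(x_j')$ through $X_j$. A boundary point of this graph lies in $\Sigma^{d-1}$. It is not sparse, since its limit sets have dimension at least $d-1$. By \eqref{Alt} it belongs to $\Sh$, and the graph extends past it. Hence $\rho_j=\rho_0$. Letting $j\to\infty$, we find that $\Sigma$ contains a Lipschitz graph over $B'_{\rho_0}$ through $0$. So $0$ is not sparse, and $0\in\Sh$. This proves (1), with the sets $S_i\times\{t_i\}$ being the connected components of $\Sh$.

For (2), by Proposition \ref{Known}(3) it suffices to consider the set $E$ of sparse points. Let $\mathcal H^\alpha_\infty$ denote the parabolic Hausdorff content. Suppose that $\mathcal H^\alpha_\infty(E)>0$ for some $\alpha>d-2$. By the density theorem \cite[2.10.19]{F}, there are $X_0\in E$ and $r_j\to0$ with
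$$\mathcal H^\alpha_\infty(E\cap Q_{r_j}(X_0))\ge cr_j^\alpha.$$
The content is upper semicontinuous under Hausdorff convergence of compact sets. So the limit set along every subsequence has positive content. But a proper algebraic subset of $\R^{d-1}\times\{t=0\}$ has dimension at most $d-2$, a contradiction.

Let $d=2$. Points of $\Sigma^0$ are isolated by Lemma \ref{Convex}. Suppose that singular points $X_j\neq0$ converge to a sparse point $0$. Choose $r_j$ with $X_j\in\partial Q_{r_j}$. Then the limit set along every subsequence meets $\partial Q_1$. This is impossible, since a proper algebraic cone in $\R$ is contained in $\{0\}$. So the closed set $\Sigma_*$ consists of isolated points, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Block}]
For $0<t_1<t_2$, the set $\{u=0\}\cap\{t_1\le t\le t_2\}$ is a compact subset of $\Omega\times(0,\infty)$. By Theorem \ref{Main}, it suffices to show that $\Sh$ is empty.

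Otherwise, $u(\cdot,t_0)$ vanishes on a compact connected hypersurface $S\subset\Omega$, and is positive on both sides of it. Let $D$ be the bounded domain enclosed by $S$. The complement of $\Omega$ is connected and unbounded, so $D\subset\Omega$. Since $u_t\ge0$, the subcaloric function $u$ vanishes on the parabolic boundary of $D\times(0,t_0)$. Hence $u(\cdot,t_0)=0$ in $D$, a contradiction.
\end{proof}

\end{document}
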